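\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage{mdframed}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\hr}{\hat\varrho}
\newcommand{\hy}{\hat y}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bH}{\mathbb H}
\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\vw}{\mathbf w}
\newcommand{\ve}{\mathbf e}
\newcommand{\vf}{\mathbf f}
\newcommand{\vg}{\mathbf g}
\newcommand{\vh}{\mathbf h}
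\newcommand{\vk}{\mathbf k}
\newcommand{\vm}{\mathbf m}
\newcommand{\vA}{\mathbf A}
\newcommand{\vF}{\mathbf F}
\newcommand{\vU}{\mathbf U}
\newcommand{\vV}{\mathbf V}
\newcommand{\vW}{\mathbf W}
\newcommand{\vY}{\mathbf Y}
\newcommand{\vphi}{\boldsymbol\varphi}
\newcommand{\vpsi}{\boldsymbol\psi}
\newcommand{\vG}{\boldsymbol\Gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathscr D}
\newcommand{\cE}{\mathscr E}
\newcommand{\cP}{\mathscr P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dd}{\,\mathrm d}


\begin{document}

\title{Compressible Navier--Stokes system in critically perforated domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the barotropic Navier--Stokes system at a fixed Mach number in a domain with many holes of the critical size, the size for which incompressible fluids obey Brinkman's law. We obtain three results:
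(i) stationary plane flows converge, for every adiabatic exponent $\gamma>1$, to a system with a linear friction that depends on the bulk viscosity and is smaller than Brinkman's whatever the viscosities;
(ii) time dependent plane flows with $\gamma>2$ obey the same law as long as the limit system has a classical solution;
(iii) in three dimensions the limit friction is strictly below the Stokes resistance for every shape of the holes, so that the usual Brinkman law is false.
In the plane, the proofs treat the mean velocity around a hole as a transport field which is constant in space and rough in time.
\end{abstract}

\subjclass[2020]{35B27, 35Q30, 76N10, 76M50}
\keywords{Compressible fluids, homogenization, Brinkman's law, rough transport}

\maketitle

\section{Introduction}

A viscous fluid that passes many small obstacles feels a friction on the large scale. For incompressible fluids this effect was described by Allaire \cite{Al}, following the work of Cioranescu and Murat \cite{CM} on the Laplace equation. Holes below a critical size leave no trace in the limit, and larger holes lead to Darcy's law. Holes of the critical size produce Brinkman's term, a linear friction given by the Stokes resistance of one hole. The time dependent problem is treated in \cite{FNN}.

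For compressible fluids only the two outer regimes are understood. Darcy's law was derived by Masmoudi \cite{Ma}, see also \cite{HKS,HNO}. Subcritical holes were shown to be invisible in \cite{FL,DFL,LS} in three dimensions and in \cite{NP,NO} in the plane; see \cite{CO} for recent work with a hard sphere pressure. At the critical size, Bella and Oschmann \cite{BO} obtained the incompressible Brinkman system by sending the Mach number to zero together with the holes. To our knowledge the critical problem at a fixed Mach number has remained open, even for stationary flows and large adiabatic exponents. The pressure and the divergence of the velocity may both concentrate at the holes in $L^2$, and every choice of oscillating test functions meets one of them.

In this paper we identify the limit in the plane, and we show that the incompressible law fails in both two and three dimensions. The density $\vr$ and the velocity $\vu$ solve

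\begin{mdframed}
\begin{align}
\partial_t\vr+\Div(\vr\vu)&=0,\label{ns1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr)&=\Div\bS(\nabla\vu)+\vr\vf+\vg\label{ns2}
\end{align}
in $\Omega_\ep\subset\R^N$, $N=2,3$, with $\vu=0$ on $\partial\Omega_\ep$. Here $\vf,\vg\in L^\infty(\Omega;\R^N)$ and
\[
p(\vr)=\vr^\gamma,\qquad \bS(\nabla\vu)=\mu(\nabla\vu+\nabla\vu^T)+\lambda\Div\vu\,\mathbb I,\qquad \mu>0,\quad 2\mu+N\lambda\ge0 .
\]
\end{mdframed}

The domain is built from a smooth bounded domain $\Omega$ and a model hole $K$. We assume that $K$ is the closure of a smooth domain, has connected complement, and satisfies $B_1\subset K\subset B_{r_1}$. Let $Z_\ep$ be the set of those $z\in\ep\mathbb Z^N$ whose cell $C_z=z+[-\ep/2,\ep/2]^N$ lies in $\Omega$, and put
\[
\Omega_\ep=\Omega\setminus\bigcup_{z\in Z_\ep}(z+aK),\qquad a=a_\ep .
\]
The size is critical if, for some $\sigma\in(0,\infty)$,
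\begin{equation}\label{crit}
\frac1{\ep^2|\log a|}\to\sigma\quad(N=2),\qquad\qquad \frac a{\ep^3}\to\sigma\quad(N=3).
\end{equation}
We assume \eqref{crit} throughout, let $\ep\to0$ along a sequence, and extend $\vr$ and $\vu$ by zero outside $\Omega_\ep$. Our results cover three situations.
\begin{itemize}
\item[(i)] For stationary plane flows and any $\gamma>1$, the limit momentum equation contains the friction
\begin{equation}\label{mstar}
\sigma m_*\vu,\qquad m_*=4\pi\mu\,\frac{2\mu+\lambda}{3\mu+\lambda},
\end{equation}
see Theorem \ref{thm:stat}.
\item[(ii)] Time dependent plane flows with $\gamma>2$ and $\lambda+\mu>0$ obey the same law on the life span of a classical solution of the limit system, see Theorem \ref{thm:evol}.
\item[(iii)] For stationary flows in three dimensions and $\gamma>3$, the friction lies between two explicit capacities, both strictly smaller than the Stokes resistance, see Theorem \ref{thm:3d}. This disproves the usual Brinkman law. We do not determine the exact law in this case.
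\end{itemize}

In the time dependent case we draw on an idea from the work of Breit, Feireisl, Hofmanov\'a and Zatorska \cite{BFHZ} on transport noise. They observed that a transport field which is constant in space does not affect the energy and pressure estimates, however large or irregular in time it may be. It acts on the renormalized density only through the increments of its primitive. There is no noise in our problem, but such a field is present near every plane hole. On each dyadic annulus the velocity equals its mean up to a small error. This mean is bounded only in $L^2$ with respect to time, and it dominates the continuity equation. We use it to carry compressed gas away from the hole, while the pressure is estimated independently of it.

The main difficulty is that the transport field may vanish, in which case gas can accumulate. In Section \ref{sec:stat} we exclude this by a local energy balance. No such balance is known for the time dependent weak solutions of Section \ref{sec:evol}. There we locate the stalled parts of the flow by a stopping time and show that their effect is bounded by a fraction, strictly less than one, of the relative dissipation. Section \ref{sec:3d} rests on the sign of the pressure alone.

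\subsection{The flow around a plane hole}

For $y\in\R^2$ write $r=|y|$ and $\hy=y/r$. Given $\ve\in\R^2$ and $\theta\in\R$, set
\begin{equation}\label{gamma}
\vh_\ve=(\ve\cdot\hy)\hy,\qquad \vG^\theta_\ve=\ve\log r+\theta\vh_\ve,\qquad\text{so that}\qquad \Div\vh_\ve=\frac{\ve\cdot\hy}r,\quad \Div\vG^\theta_\ve=(1+\theta)\frac{\ve\cdot\hy}r .
\end{equation}
The solenoidal field $\vG^{-1}_\ve$ is the Stokeslet. Kelvin's solution of the Lam\'e system is
\[
\vG_\ve:=\vG_\ve^{\kappa-1},\qquad \kappa=\frac{2\mu}{3\mu+\lambda}\in(0,1].
\]
A computation in polar coordinates gives, for $r>0$,
\begin{gather}
\Div\bS(\nabla\vG_\ve)=0,\qquad \int_{\partial B_r}\bS(\nabla\vG_\ve)\hy=m_*\ve,\label{kelvin}\\
\int_{\partial B_r}\bS(\nabla\vG_\ve):\nabla\vh_\ve=0,\qquad r\int_{\partial B_r}\bS(\nabla\vh_\ve):\nabla\vh_\ve=\pi(3\mu+\lambda)|\ve|^2 .\label{ortho}
\end{gather}

The following formal argument explains \eqref{mstar}. At distance $r$ from a hole the viscous stress has size $\ep^2/r$. This is very large on almost all of the $\ep^{-2}$ dyadic scales between $a$ and $\ep$. A pressure of that size requires a strong compression. However, a particle crosses the annulus in a time of order $r$, during which its density changes only by a factor $1+O(\ep^2)$. Hence the pressure should be negligible, and the flow should follow Kelvin's solution rather than the Stokeslet.

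\subsection{Comparison with Allaire, Bella and Oschmann}

Allaire's friction in the plane is $4\pi\mu\sigma\vu$. The coefficient $m_*$ lies in $[2\pi\mu,4\pi\mu)$ and approaches $4\pi\mu$ only as $\lambda\to\infty$. Our proofs apply without change to $p=\vr^\gamma/\mathrm{Ma}^2$ with any fixed Mach number $\mathrm{Ma}$, and neither $m_*$ nor the bounds in (iii) depend on it. So the smallness of the Mach number relative to $\ep$ in \cite{BO} is not a technical restriction.

We take the oscillating test functions from \cite{CM,Al} and the effective viscous flux from Lions \cite{Li}. The relative energy inequality is that of \cite{FJN}; it was combined with correctors in the Darcy regime in \cite{HNO}.

\section{Stationary flows}\label{sec:stat}

In this section $N=2$ and $\gamma>1$, or $N=3$ and $\gamma>3$. Given $M>0$, a stationary weak solution is a pair $(\vr_\ep,\vu_\ep)$ with the following properties.
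\begin{itemize}
\item We have $\vu_\ep\in W^{1,2}_0(\Omega_\ep)$, $0\le\vr_\ep\in L^{2\gamma}(\Omega_\ep)$ and $\int\vr_\ep=M$.
\item The equation $\Div(\vr_\ep\vu_\ep)=0$ holds in $\mathcal D'(\R^N)$.
\item The stationary version of \eqref{ns2} holds in $\mathcal D'(\Omega_\ep)$.
\end{itemize}
For the existence theory see \cite[Chapter 6]{Li} and \cite[Chapter 4]{NS}. The limit system has the form
\begin{equation}\label{limit}
\Div(\vr\vu)=0,\qquad \Div(\vr\vu\otimes\vu)+\nabla p(\vr)+\vF=\Div\bS(\nabla\vu)+\vr\vf+\vg\quad\text{in }\Omega,\qquad\int_\Omega\vr=M .
\end{equation}

\begin{Theorem}\label{thm:stat}
Let $N=2$ and $\gamma>1$, and let $(\vr_\ep,\vu_\ep)$ be stationary weak solutions. Along a subsequence,
\begin{equation}\label{conv}
\vu_\ep\rightharpoonup\vu\ \text{ in }W^{1,2}_0(\Omega),\qquad \vr_\ep\to\vr\ \text{ in }L^q(\Omega)\text{ for all }q<2\gamma .
\end{equation}
Every such limit solves \eqref{limit} with $\vF=\sigma m_*\vu$.
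\end{Theorem}

We first establish the part of the theorem that does not depend on the dimension.

\begin{Proposition}\label{prop:macro}
Let $N=2$, $\gamma>1$ or $N=3$, $\gamma>3$. Then $\vr_\ep$ is bounded in $L^{2\gamma}(\Omega)$ and \eqref{conv} holds along a subsequence. The limit solves \eqref{limit} with some $\vF\in L^2(\Omega)$, and
\begin{equation}\label{defect}
\bS(\nabla(\vu_\ep-\vu)):\nabla(\vu_\ep-\vu)\to\vF\cdot\vu\quad\text{in }\mathcal D'(\Omega).
\end{equation}
\end{Proposition}

\subsection{Notation near a plane hole}\label{sec:not}

For $N=2$ we work in the discs $B(z,R)$, with
\[
y=x-z,\qquad R=e^{-1/\ep},\qquad L=\log(R/a),\qquad s=s(r)=L^{-1}\log(r/a).
\]
By \eqref{crit} we have $\ep^2L\to1/\sigma$ and $\#Z_\ep\le CL$. For $\delta\in(0,1/10)$ let $\Phi$ be a smooth function with
\begin{equation}\label{Phi}
\Phi=0\text{ on }(-\infty,\delta],\qquad\Phi=1\text{ on }[1-\delta,\infty),\qquad0\le\Phi'\le1+3\delta .
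\end{equation}
Then $\|\Phi'-1\|^2_{L^2(0,1)}\le C\delta$ and $|\Phi(s)-s|\le C\delta$ on $[0,1]$.

Let $\vv\in W^{1,2}(B_R)$ vanish on $B_a$, and let $\vA_\vv(s)$ be its mean over the circle with parameter $s$. Then $\vA_\vv(0)=0$, and the Cauchy--Schwarz and Wirtinger inequalities give
\begin{equation}\label{means}
\int_0^1|\vA_\vv'|^2\dd s\le\frac L{2\pi}\|\nabla\vv\|^2_{L^2(B_R)},\qquad \int_{B_R\setminus B_a}\frac{|\vv-\vA_\vv|^2}{r^2}\le\|\nabla\vv\|^2_{L^2(B_R)} .
\end{equation}
If $\vv\in W^{1,2}_0(\Omega_\ep)$, its means over $\partial B(z,R)$ and over $C_z$ differ by at most $C\sqrt{\log(\ep/R)}\,\|\nabla\vv\|_{L^2(C_z)}$. Since $\ep^2\log(\ep/R)\to0$, every $\vphi\in C^1(\overline\Omega)$ satisfies
\begin{equation}\label{sample}
\frac1L\sum_{z\in Z_\ep}\vphi(z)\cdot\vA_{\vv,z}(1)=\sigma\int_\Omega\vphi\cdot\vv+o(1)\,\|\vphi\|_{C^1}\|\nabla\vv\|_{L^2}.
\end{equation}

Given $\Lambda\ge4$ and radii $r_k$ with $r_{k+1}=r_k/2$, we put
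\[
\cA_k=\{r_k/2<r\le r_k\},\qquad\cA_k^\Lambda=\{r_k/4<r<2\Lambda r_k\}.
\]
No point lies in more than $C\log\Lambda$ of the sets $\cA_k^\Lambda$. On $\cA_k^\Lambda$ we have Poincar\'e's inequality $\|\vv-\vA_\vv(s(r_k))\|_{L^2}\le C_\Lambda r_k\|\nabla\vv\|_{L^2}$.

For every unit vector $\ve$ there is a function $\Psi_k\in C_c^\infty(\cA_k^\Lambda)$ with
\begin{equation}\label{Psi}
r_k\,\ve\cdot\nabla\Psi_k\ge1_{\cA_k}-\frac C\Lambda1_{\supp\Psi_k},\qquad|\supp\Psi_k|\le C\Lambda r_k^2,\qquad|\nabla^j\Psi_k|\le Cr_k^{-j}\quad(j\le2).
\end{equation}
Indeed, for $r_k=1$ and $\ve=(1,0)$ take $\Psi_k=\chi(y_1/\Lambda)\int_0^{y_1}\omega(\xi,y_2)\dd\xi$. Here $\omega\ge0$ is smooth, equals $1$ on $\cA_k$ and is supported in $\{1/3\le r\le2\}$, while $\chi\in C_c^\infty(-1,1)$ equals $1$ on $[-1/2,1/2]$. The general case follows by rotation and scaling.

\subsection{Uniform bounds}

The next lemma is a form of Allaire's restriction operator \cite{Al}, see also \cite{DFL}. We recall the argument.

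\begin{Lemma}\label{lem:bog}
For every $h\in L^2(\Omega_\ep)$ with zero mean there is $\vphi\in W^{1,2}_0(\Omega_\ep)$ with $\Div\vphi=h$ and $\|\vphi\|_{W^{1,2}}\le C\|h\|_{L^2}$, where $C$ is independent of $\ep$.
\end{Lemma}

\begin{proof}
Extend $h$ by zero and solve $\Div\vphi_0=h$ in $W^{1,2}_0(\Omega)$. Let $\vm_z$ be the mean of $\vphi_0$ over $B=B(z,2r_1a)$. By \eqref{crit} it differs from the mean over $C_z$ by at most $C\ep^{-N/2}\|\nabla\vphi_0\|_{L^2(C_z)}$. Hence $\ep^N\sum_z|\vm_z|^2\le C\|h\|^2_{L^2}$.

The field $\vphi_0-\vm_z$ is solenoidal in the hole. Cutting it off and correcting the divergence in $B\setminus(z+aK)$, we extend it from the hole to a solenoidal $\vphi_z\in W^{1,2}_0(B)$. By scale invariance, $\|\nabla\vphi_z\|_{L^2}\le C\|\nabla\vphi_0\|_{L^2(B)}$.

The constant $\vm_z$ has a solenoidal extension $\vpsi_z\in W^{1,2}_0(C_z)$ from the hole with $\|\nabla\vpsi_z\|_{L^2}^2\le C\ep^N|\vm_z|^2$. For $N=3$ we rescale a fixed extension. For $N=2$ we multiply the linear stream function of $\vm_z$ by $1-\Phi(s)$. Now $\vphi=\vphi_0-\sum_z(\vphi_z+\vpsi_z)$ has the required properties.
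\end{proof}

Write $p_\ep=p(\vr_\ep)$. Since $\vr_\ep\in L^{2\gamma}$, the DiPerna--Lions theory \cite{DL} gives
\begin{equation}\label{ren}
\Div(p_\ep\vu_\ep)+(\gamma-1)p_\ep\Div\vu_\ep=0\ \text{ in }\mathcal D'(\R^N),\qquad\int\vr_\ep\Div\vu_\ep=0 .
\end{equation}
Both $p_\ep$ and $\vr_\ep|\vu_\ep|^2$ belong to $L^2$, so the momentum equation may be tested with any element of $W^{1,2}_0(\Omega_\ep)$. We test with $\varphi\vu_\ep$, where $\varphi\in C^1(\overline\Omega)$, and use the continuity equation and \eqref{ren}. This yields
\begin{equation}\label{loc}
\int\varphi\,\bS(\nabla\vu_\ep):\nabla\vu_\ep=\int\Big(\tfrac12\vr_\ep|\vu_\ep|^2\vu_\ep+\tfrac\gamma{\gamma-1}p_\ep\vu_\ep-\bS(\nabla\vu_\ep)\vu_\ep\Big)\cdot\nabla\varphi+\int\varphi(\vr_\ep\vf+\vg)\cdot\vu_\ep .
\end{equation}
Take $\varphi=1$ and interpolate the density between $L^1$ and $L^{2\gamma}$. We find $\|\nabla\vu_\ep\|_{L^2}\le C(1+\|\vr_\ep\|_{L^{2\gamma}}^\beta)$, with $\beta=1/5$ if $N=3$ and any $\beta>0$ if $N=2$.

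By the mass constraint, $p_\ep\le C$ on half of $\Omega_\ep$. The mean of $p_\ep$ is therefore controlled by its oscillation, and Lemma \ref{lem:bog} gives
\[
\|\vr_\ep\|_{L^{2\gamma}}^\gamma=\|p_\ep\|_{L^2}\le C\big(1+\|\nabla\vu_\ep\|_{L^2}+\|\vr_\ep(1+|\vu_\ep|^2)\|_{L^2}\big)\le C\big(1+\|\vr_\ep\|_{L^{2\gamma}}^{1+2\beta}\big).
\]
As we may take $1+2\beta<\gamma$, we conclude that
\begin{equation}\label{bounds}
\|\vu_\ep\|_{W^{1,2}}+\|p_\ep\|_{L^2}+\|\vr_\ep|\vu_\ep|^2\|_{L^{q_0}}\le C\qquad\text{for some }q_0>2 .
\end{equation}

\subsection{Proof of Proposition \ref{prop:macro}}

Let $\Delta^{-1}$ denote the Newtonian potential on $\R^N$, and set
\[
\bH_\ep=\nabla\Delta^{-1}\big(1_\Omega(\vr_\ep\vf+\vg)\big)-\vr_\ep\vu_\ep\otimes\vu_\ep,\qquad\Sigma_\ep=\bS(\nabla\vu_\ep)-p_\ep\mathbb I+\bH_\ep,\qquad\vF_\ep=\Div\Sigma_\ep .
\]
The first part of $\bH_\ep$ is compact in $C(\overline\Omega)$ because $2\gamma>N$. In particular $\bH_\ep$ is bounded in $L^{q_0}$. The momentum equation says that the functional $\vF_\ep\in W^{-1,2}(\Omega)$ vanishes on $W^{1,2}_0(\Omega_\ep)$.

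Let $\chi_\ep$ be the sum over $z\in Z_\ep$ of cut-off functions equal to $1$ on the holes. For $N=2$ we use $1-\Phi(s)$, and for $N=3$ a fixed bump function of $(x-z)/a$. Then $|\supp\chi_\ep|\to0$ and $\int_{C_z}|\nabla\chi_\ep|^2\le C\ep^N$. For $\vphi\in W^{1,2\gamma}_0(\Omega)$ we have
\begin{equation}\label{Feps}
\langle\vF_\ep,\vphi\rangle=-\int\Sigma_\ep:\nabla(\chi_\ep\vphi),\qquad|\langle\vF_\ep,\vphi\rangle|\le C\Big(\ep^N\sum_z\sup_{C_z}|\vphi|^2\Big)^{1/2}+o(1)\|\nabla\vphi\|_{L^{2\gamma}} .
\end{equation}
Pass to a subsequence along which $\vu_\ep\rightharpoonup\vu$, $\vr_\ep\rightharpoonup\vr$ and $\vF_\ep\rightharpoonup\vF$. By \eqref{Feps} we have $\vF\in L^2(\Omega)$. Moreover $\Div(\vr\vu)=0$ in $\mathcal D'(\R^N)$, so that $\int\vr\Div\vu=0$.

For $\eta\in C_c^\infty(\Omega)$ put $\vphi_\ep=\eta\nabla\Delta^{-1}(\vr_\ep-\vr)$. This sequence tends to zero weakly in $W^{1,2\gamma}$ and uniformly. Thus $\langle\vF_\ep,\vphi_\ep\rangle\to0$ by \eqref{Feps}. We also have $\int\bH_\ep:\nabla\vphi_\ep\to0$, because $\Div(\vr_\ep\vu_\ep\otimes\vu_\ep)=\vr_\ep\vu_\ep\cdot\nabla\vu_\ep$ is bounded in $L^1$. Two integrations by parts in the viscous term now give Lions' identity
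\[
\int\eta\big(p_\ep-(2\mu+\lambda)\Div\vu_\ep\big)(\vr_\ep-\vr)\to0 .
\]
The integrand is equi-integrable, so we may take $\eta=1$. By \eqref{ren}, $\int\Div\vu_\ep\,(\vr_\ep-\vr)\to0$. It follows that $\int(\vr_\ep^\gamma-\vr^\gamma)(\vr_\ep-\vr)\to0$, which proves \eqref{conv}.

Consequently $p_\ep\rightharpoonup p(\vr)$ in $L^2$, the tensors $\bH_\ep$ converge strongly in $L^2$, and \eqref{limit} holds. The limit satisfies \eqref{loc} for $\varphi\in C_c^\infty(\Omega)$, with the additional term $\int\varphi\,\vF\cdot\vu$ on the left. The right-hand side of \eqref{loc} passes to the limit, and \eqref{defect} follows.\qed

\subsection{A single hole}

Let $N=2$. In the following lemma $a<R$ are arbitrary and $L=\log(R/a)$. We consider $\vu\in W^{1,2}(B_R)$ vanishing on $aK$, a function $0\le p\in L^2(B_R)$ and $\bH\in L^2(B_R)$. With $\Sigma=\bS(\nabla\vu)-p\mathbb I+\bH$, we assume that
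\begin{equation}\label{cell}
\Div(p\vu)+(\gamma-1)p\Div\vu=0\ \text{ in }B_R,\qquad\Div\Sigma=0\ \text{ in }B_R\setminus aK .
\end{equation}
The force $\vk\in\R^2$ on the hole is defined by $\vk\cdot\ve=\int_{B_R}\Sigma:\nabla\vw$. Here $\vw\in W^{1,2}(B_R)$ is any field that vanishes on $aK$ and equals $\ve$ on $\partial B_R$.

\begin{Lemma}\label{lem:hole}
For every $\eta>0$ there is $C_\eta$ such that, whenever $L\ge C_\eta$,
\[
|L\vk-m_*\vA_\vu(1)|\le\sqrt L\,\Big(\eta\big(\|\nabla\vu\|_{L^2}+\|p\|_{L^2}\big)+C_\eta\|\bH\|_{L^2}\Big).
\]
\end{Lemma}

\begin{proof}
The left-hand side is always at most $C\sqrt L(\|\nabla\vu\|_{L^2}+\|p\|_{L^2}+\|\bH\|_{L^2})$. Also, \eqref{cell} is invariant under multiplication of $(\vu,p,\bH)$ by a positive constant. So if the lemma fails, there is a sequence of solutions, whose index we suppress, with
\begin{equation}\label{norm}
L\to\infty,\qquad\sqrt L\big(\|\nabla\vu\|_{L^2}+\|p\|_{L^2}\big)=1,\qquad\sqrt L\|\bH\|_{L^2}\to0,\qquad|L\vk-m_*\vA_\vu(1)|\ge\eta .
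\end{equation}
By \eqref{means} we may assume that $\vA_\vu\to\vA$ uniformly on $[0,1]$, where $\vA\in W^{1,2}(0,1)$ and $\vA(0)=0$. We may also assume that $L\vk\to\vk_*$. Finally, we may assume that the images of the measures $L(|\nabla\vu|^2+p^2)\dd x$ under $x\mapsto\max\{s,0\}$ converge to a measure $\mathfrak n$ on $[0,1]$. Let $s_0$ be the largest zero of $\vA$.

For $\phi\in C_c^\infty(0,1)$ we compute the force with $\vw=\ve\int_0^s\phi+\theta L^{-1}\phi(s)\vh_\ve$. Since $L\nabla\vw=\phi(s)\nabla\vG_\ve^\theta+O(1/(Lr))$, we obtain
\begin{equation}\label{force}
\vk_*\cdot\ve\int_0^1\phi=\lim\int\phi(s)\,\bS(\nabla\vu):\nabla\vG^\theta_\ve-(1+\theta)\phi(s)\,p\,\frac{\ve\cdot\hy}r .
\end{equation}

\emph{Step 1: $m_*\vA'=\vk_*$ on $(s_0,1)$.} Let $J\subset(s_0,1)$ be a compact interval, and consider the radii $r_k=2^{-k}$ for which $\cA_k$ meets $\{s\in J\}$. There are at most $CL$ of them. The constant vectors $\vV_k=\vA_\vu(s(r_k))$ eventually satisfy $|\vV_k|\ge c_J>0$. Let $\pi_k$ and $n_k$ be the norms of $p$ and $\nabla\vu$ in $L^2(\cA_k^\Lambda)$. We test the first equation in \eqref{cell} with the function $\Psi_k$ that belongs to the direction of $\vV_k$:
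\[
\int p\,\vV_k\cdot\nabla\Psi_k=(\gamma-1)\int p\Div\vu\,\Psi_k-\int p\,(\vu-\vV_k)\cdot\nabla\Psi_k\le C_\Lambda\pi_kn_k .
\]
By \eqref{Psi} this implies $r_k^{-1}\int_{\cA_k}p\le C\Lambda^{-1/2}\pi_k+C_\Lambda c_J^{-1}\pi_kn_k$. Summing over $k$ and using \eqref{norm}, we get
\[
\int_{\{s\in J\}}\frac pr\le C\Big(\frac{\log\Lambda}\Lambda\Big)^{1/2}+\frac{C_\Lambda}{c_JL}.
\]
As $\Lambda$ is arbitrary, the pressure term in \eqref{force} vanishes in the limit when $\supp\phi\subset(s_0,1)$. Take $\theta=\kappa-1$. By the symmetry of $\bS$, \eqref{kelvin} and \eqref{means},
\[
\int\phi(s)\,\bS(\nabla\vu):\nabla\vG_\ve=-\int\frac{\phi'(s)}{Lr}\,\vu\cdot\bS(\nabla\vG_\ve)\hy\to-m_*\int_0^1\phi'\vA\cdot\ve\dd s .
\]
This proves the claim.

\emph{Step 2: if $s_0>0$, then $\vk_*=0$.} For small $\delta>0$ let $J=[s_0-\delta,s_0-\delta/2]$. Let $\phi$ be affine on $J$, equal to $1$ to the left of $J$ and equal to $0$ to the right of it. We test the second equation in \eqref{cell} with $\phi(s)\vu$ and the first with $\phi(s)$. This gives
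\[
L\int\phi\,\bS(\nabla\vu):\nabla\vu\le o(1)+\frac C\delta\int_{\{s\in J\}}(|\Sigma|+p)\frac{|\vu|}r .
\]
By \eqref{means}, the norm of $\vu/r$ in $L^2(\{s\in J\})$ is at most $C\sqrt{\delta L}\max_J|\vA_\vu|+L^{-1/2}$. Since $\vA(s_0)=0$, we have $\max_J|\vA|\le C\sqrt\delta$. The upper limit of the right-hand side above is therefore at most $C\mathfrak n(J)^{1/2}$, and this tends to zero with $\delta$.

We have the pointwise bound $|\bS(\nabla\vu)|^2\le C\,\bS(\nabla\vu):\nabla\vu$. Hence $L\int_{\{s<s_0/2\}}|\bS(\nabla\vu)|^2\to0$. Now \eqref{force} with $\theta=-1$ and $\supp\phi\subset(0,s_0/2)$ gives $\vk_*=0$.

If $s_0=0$, Step 1 shows that $m_*\vA(1)=\vk_*$. If $s_0>0$, the two steps show that $\vk_*=0$ and $\vA(1)=\vA(s_0)=0$. Both cases contradict \eqref{norm}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stat}}

Lemma \ref{lem:hole} applies to $(\vu_\ep,p_\ep,\bH_\ep)$ in each disc $B(z,R)$. Let $\vk_z$ denote the corresponding force. The $L^2$ norm of $\bH_\ep$ on the union of the discs tends to zero, because $\bH_\ep$ is bounded in $L^{q_0}$. Using $\#Z_\ep\le CL$ and \eqref{bounds}, we get
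\[
\limsup_{\ep\to0}\sum_z\Big|\vk_z-\frac{m_*}L\vA_{\vu_\ep,z}(1)\Big|\le C\eta\qquad\text{for every }\eta>0 .
\]
For $\vphi\in C_c^\infty(\Omega)$, the first identity in \eqref{Feps} gives $\langle\vF_\ep,\vphi\rangle=\sum_z\vk_z\cdot\vphi(z)+o(1)$. In view of \eqref{sample}, $\vF=\sigma m_*\vu$.\qed

\section{Time dependent flows}\label{sec:evol}

In this section $N=2$, $\gamma>2$ and $\lambda+\mu>0$; the last condition means that $\kappa<1$. Let $P(\vr)=\vr^\gamma/(\gamma-1)$. We consider finite energy weak solutions in $(0,T)\times\Omega_\ep$, which exist for all data of finite energy \cite{Li,FNP}.
\begin{itemize}
\item We have $\vu_\ep\in L^2(0,T;W^{1,2}_0(\Omega_\ep))$, $0\le\vr_\ep\in C_w([0,T];L^\gamma)$ and $\vr_\ep\vu_\ep\in C_w([0,T];L^{2\gamma/(\gamma+1)})$.
\item Equation \eqref{ns1} holds in $\mathcal D'((0,T)\times\R^2)$, and \eqref{ns2} holds in $\mathcal D'((0,T)\times\Omega_\ep)$.
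\item For a.a. $\tau\in(0,T)$,
\[
\Big[\int\tfrac12\vr_\ep|\vu_\ep|^2+P(\vr_\ep)\Big]_0^\tau+\int_0^\tau\!\!\int\bS(\nabla\vu_\ep):\nabla\vu_\ep\le\int_0^\tau\!\!\int(\vr_\ep\vf+\vg)\cdot\vu_\ep .
\]
\end{itemize}
The limit system is
\begin{equation}\label{brink}
\begin{gathered}
\partial_t\hr+\Div(\hr\vU)=0,\qquad\vU|_{\partial\Omega}=0,\\
\partial_t(\hr\vU)+\Div(\hr\vU\otimes\vU)+\nabla p(\hr)+\sigma m_*\vU=\Div\bS(\nabla\vU)+\hr\vf+\vg .
\end{gathered}
\end{equation}
We call a solution classical if $\hr>0$ and $\vU$ belong to $C^1([0,T]\times\overline\Omega)$ and $\vU\in C([0,T];C^2(\overline\Omega))$. The distance to such a solution is measured by the relative energy
\[
\cE_\ep(t)=\int_{\Omega_\ep}\tfrac12\vr_\ep|\vu_\ep-\vU|^2+P(\vr_\ep)-P'(\hr)(\vr_\ep-\hr)-P(\hr).
\]

\begin{Theorem}\label{thm:evol}
Let $N=2$, $\gamma>2$ and $\lambda+\mu>0$. Let $(\hr,\vU)$ be a classical solution of \eqref{brink} on $[0,T]$, and let $(\vr_\ep,\vu_\ep)$ be finite energy weak solutions with $\cE_\ep(0)\to0$. Then $\cE_\ep(\tau)\to0$ for a.a. $\tau\in(0,T)$. In particular,
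\[
\vr_\ep\to\hr\ \text{ in }L^\gamma((0,T)\times\Omega),\qquad\sqrt{\vr_\ep}\,(\vu_\ep-\vU)\to0\ \text{ in }L^2((0,T)\times\Omega).
\]
\end{Theorem}

No smallness of the data is assumed. From now on we write $\vr$, $\vu$, $p$ for $\vr_\ep$, $\vu_\ep$, $p(\vr_\ep)$ and use the notation of Section \ref{sec:not}. The symbol $o(1)$ refers to $\ep\to0$ with all other parameters fixed. The constants $C$ do not depend on $\ep$, $\delta$ or $\Lambda$.

The energy inequality bounds $\vr$ in $L^\infty L^\gamma$, $\sqrt\vr\,\vu$ in $L^\infty L^2$ and $\vu$ in $L^2W^{1,2}$. Fix $q\in(2,\gamma)$. By Sobolev's embedding, $\vr|\vu|^2$ is bounded in $L^1L^q$ and $\vr\vu$ in $L^2L^q$. Since $1/r$ is locally in $L^{q'}$ and $R$ is exponentially small,
\begin{equation}\label{inertia}
\sum_z\int_0^T\!\!\int_{B(z,R)}\frac{\vr(1+|\vu|^2)}r+\sup_t\sum_z\int_{B(z,R)}\vr(1+|\vu|)\to0 .
\end{equation}
By \cite{DL}, the density is a renormalized solution and is continuous in time with values in $L^1$.

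\subsection{The pressure estimate}

Near the holes we normalize the pressure and the measure by
\[
\Pi=Lr\,p,\qquad\dd\fm=\sum_{z}1_{\{4r_1a<r<R\}}\frac{\dd x\dd t}{L^2r^2}\quad\text{on }(0,T)\times\Omega .
\]
The total mass of $\fm$ is bounded.

\begin{Lemma}\label{lem:press}
For every $\Lambda>0$ we have $\limsup_{\ep\to0}\int\Pi\min\{\Pi,\Lambda\}\dd\fm\le C$. Consequently, for any measurable sets $G_\ep$,
\begin{equation}\label{equi}
\limsup_{\ep\to0}\int_{G_\ep}\Pi\dd\fm\le C\limsup_{\ep\to0}\fm(G_\ep)^{1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
Fix $z$ and one of the four signed coordinate directions $\ve$. Choose a smooth $\zeta$ with $0\le\zeta\le1$ and $|\nabla\zeta|\le C/r$. We require that it equals $1$ on $\{4r_1a<r<R,\ y\cdot\ve\ge r/\sqrt2\}$ and is supported in $\{2r_1a<r<2R,\ y\cdot\ve>r/2\}$. Its support lies in a square $D\subset C_z\cap\{y\cdot\ve>r_1a\}$ of side $R^{1/4}$, and this square misses the hole.

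Put $h=\zeta p/(1+\Pi/\Lambda)$. Then $0\le h\le\min\{p,\Lambda/r\}$, and renormalization gives
\[
\partial_th+\Div(h\vu)=h_0,\qquad|h_0|\le C\Lambda\big(r^{-2}|\vu|+r^{-1}|\nabla\vu|\big)1_{\supp\zeta}.
\]
By the argument for \eqref{means}, $\|h_0\|_{L^2L^1}\le C\Lambda L^{3/2}$. Moreover $\|h\|_{L^\infty L^m}\le C_m\Lambda R^{2/m-1}$ for $1\le m<2$.

Let $\mathcal B$ be Bogovskii's integral operator on $D$, see \cite[Section III.3]{Ga}. It satisfies $\Div\mathcal Bh=h-\omega_D\int h$, where $\omega_D$ is a bump function with $|\omega_D|\le CR^{-1/2}$. For $1<m<\infty$ and compactly supported $\vv$ we have, with scale invariant constants,
\[
\|\nabla\mathcal Bh\|_{L^m}\le C_m\|h\|_{L^m},\qquad\|\mathcal B\Div\vv\|_{L^m}\le C_m\|\vv\|_{L^m},\qquad|\mathcal Bh|\le C|h|*|y|^{-1}.
\]
We test \eqref{ns2} with $\mathcal Bh$, which is justified by mollification as in \cite{FNP}. The resulting terms are estimated as follows.
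\begin{itemize}
\item The viscous term is at most $C\|\nabla\vu\|_{L^2((0,T)\times C_z)}\|h\|_{L^2}$.
\item The term with $\omega_D$ is at most $C\Lambda R^{1/2}$.
\item The convective term and the forces are at most $C\|h\|_{L^\infty L^{q'}}$.
\item The term with $\partial_t\mathcal Bh$ is at most $C\|h\vu\|_{L^2L^{q'}}+CR^{(2/q'-1)/4}\|h_0\|_{L^2L^1}$. Here $\|h\vu\|_{L^2L^{q'}}\le C\|h\|_{L^\infty L^m}$ for a fixed $m\in(q',2)$.
\item The terms at $t=0$ and $t=T$ are at most $C\|h\|_{L^\infty L^m}$ for a fixed $m<2$ close to $2$, by Sobolev's embedding.
\end{itemize}
All terms but the first are thus bounded by $C\Lambda L^2R^c$ for some $c>0$. Since $h^2\le ph$, we obtain
\[
\int_0^T\!\!\int ph\le C\|\nabla\vu\|^2_{L^2((0,T)\times C_z)}+C\Lambda L^2R^c .
\]
Now $ph\ge\frac12\zeta\,\Pi\min\{\Pi,\Lambda\}/(Lr)^2$, and summation over $\ve$ and $z$ proves the first claim. The second follows from $\Pi\le\Lambda+\Lambda^{-1}\Pi\min\{\Pi,\Lambda\}$ by optimizing in $\Lambda$.
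\end{proof}

\subsection{The relative energy inequality}

Fix $\delta$ and $\Phi$ as in \eqref{Phi}. Set $\vU_\ep=\vU$ outside the discs, and
\[
\vU_\ep=\Phi(s)\vU+(\kappa-1)L^{-1}\Phi'(s)\,\vh_\vU\qquad\text{in }B(z,R).
\]
This field vanishes on $\partial\Omega_\ep$ for small $\ep$. Write $\vU_z=\vU(t,z)$, and let $\mathcal S$ be the part of the discs where $\delta\le s\le1-\delta$. In $B(z,R)$ we have
\begin{equation}\label{gradU}
\nabla\vU_\ep=L^{-1}\Phi'(s)\nabla\vG_{\vU_z}+O_\delta\big(1_{\mathcal S}L^{-2}r^{-1}\big)+O(1).
\end{equation}
The two error terms tend to zero in $L^2$ on the union of the discs. The field $\vv=\vu-\vU_\ep$ is bounded in $L^2(0,T;W^{1,2}_0(\Omega_\ep))$. For $\tau\in(0,T)$ we define
\begin{equation}\label{DP}
\cD=\int_0^\tau\!\!\int\bS(\nabla\vv):\nabla\vv\ge\mu\int_0^\tau\!\!\int|\nabla\vv|^2,\qquad\cP=-\kappa\int_{\{t<\tau\}}\Pi\,\Phi'(s)\,\vU_z\cdot\hy\dd\fm .
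\end{equation}

\begin{Lemma}\label{lem:rel}
For a.a. $\tau\in(0,T)$,
\[
\cE_\ep(\tau)+\cD\le\cP+C\int_0^\tau\Big(\cE_\ep+\cE_\ep^{1/2}\|\nabla\vv\|_{L^2}\Big)\dd t+C\sqrt\delta+o(1).
\]
\end{Lemma}

\begin{proof}
By \eqref{inertia}, replacing $\vU$ by $\vU_\ep$ changes $\cE_\ep$ by $o(1)$, uniformly in time. The relative energy inequality of \cite{FJN} holds for every finite energy weak solution and every $C^1$ pair with positive density and velocity vanishing on the boundary. For $(\hr,\vU_\ep)$ it gives $\cE_\ep(\tau)+\cD\le o(1)+\int_0^\tau\int_{\Omega_\ep}\mathcal R$, where
\begin{align*}
\mathcal R={}&-\vr(\partial_t\vU_\ep+\vu\cdot\nabla\vU_\ep)\cdot\vv-\bS(\nabla\vU_\ep):\nabla\vv+(\vr\vf+\vg)\cdot\vv\\
&+(\hr-\vr)\partial_tP'(\hr)+\nabla P'(\hr)\cdot(\hr\vU_\ep-\vr\vu)-\big(p(\vr)-p(\hr)\big)\Div\vU_\ep .
\end{align*}

We begin with the viscous term. By \eqref{kelvin} and the trace inequality on $\partial B_R$,
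\[
\int_{B_R\setminus B_a}\bS(\nabla\vG_\ve):\nabla\vv=m_*\ve\cdot\vA_\vv(1)+O\big(|\ve|\,\|\nabla\vv\|_{L^2(B_R)}\big).
\]
We combine this with \eqref{gradU}, the bound $\|\Phi'-1\|_{L^2}\le C\sqrt\delta$ and \eqref{sample}. The result is
\[
-\int_0^\tau\!\!\int\bS(\nabla\vU_\ep):\nabla\vv=\int_0^\tau\!\!\int\big(\Div\bS(\nabla\vU)-\sigma m_*\vU\big)\cdot\vv+O(\sqrt\delta)+o(1).
\]

By \eqref{inertia} and \eqref{gradU}, in all other terms except $p(\vr)\Div\vU_\ep$ we may replace $\vU_\ep$ by $\vU$ at the cost of $o(1)$. Inserting \eqref{brink}, we find that $\mathcal R$ may be replaced by
\begin{align*}
&(\hr-\vr)\big(\partial_t\vU+\vU\cdot\nabla\vU-\vf+\nabla P'(\hr)\big)\cdot\vv-\vr\big((\vu-\vU)\cdot\nabla\vU\big)\cdot\vv\\
&\qquad-\big(p(\vr)-p(\hr)-p'(\hr)(\vr-\hr)\big)\Div\vU-p(\vr)\Div(\vU_\ep-\vU).
\end{align*}
Since $\gamma\ge2$, we have $\|\vr-\hr\|^2_{L^2(\Omega_\ep)}\le C\cE_\ep$. So the first three terms have the required bound.

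In the last term we use \eqref{gradU}. By \eqref{gamma} its leading part gives $\cP$. The part of order $L^{-2}r^{-1}$ gives $O_\delta(L^{-1})\int\Pi\dd\fm=o(1)$, by Lemma \ref{lem:press}. The bounded part is controlled by $\sum_z\int_{B(z,R)}p(\vr)\le C\cE_\ep+o(1)$.
\end{proof}

\subsection{Transport by the mean velocity}

Fix $\tau$, and let $\Lambda\ge4$ and $r_k=2^{-k}\Lambda^{-2}$. We only use those $k$ for which $s_k=s(r_k)$ lies in $[\delta/2,1-\delta/2]$. There are at most $CL$ of them. For small $\ep$ the annuli $\cA_k$ cover $\mathcal S$, and $\cA_k^\Lambda\subset\{4r_1a<r<R\}$.

Fix a hole. The transport field on $\cA_k$ is $\vA_k(t)=\vA_{\vu(t)}(s_k)$. Divide $(0,\tau)$ into $2^k$ equal intervals $I$, which we call the intervals of level $k$. Let $\vV_I$ be the mean of $\vA_k$ over $I$, and call $I$ \emph{stalled} if $|\vV_I|\le\delta$. Let $r_*(t)$ be the largest $r_k$ such that the interval of level $k$ containing $t$ is stalled, with $r_*(t)=0$ if there is none. We denote by $\cZ$ the union over all holes of the sets $\{(t,x):t<\tau,\ r\le r_*(t)\}$.

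\begin{Lemma}\label{lem:sweep}
If $\Lambda$ is large enough, depending on $\delta$, then
\[
\limsup_{\ep\to0}\int_{((0,\tau)\times\mathcal S)\setminus\cZ}\Pi\dd\fm\le C\delta .
\]
\end{Lemma}

\begin{proof}
\emph{Step 1: the primitive of the fluctuation is small.} On an interval $I$ of level $k$, let $\vY_k$ be the primitive of $\vA_k-\vV_I$ that vanishes at both ends of $I$. Let $\Delta_j$ be the difference of the conditional expectations with respect to the intervals of levels $j$ and $j-1$. The primitive of $\Delta_jF$ vanishes at the ends of all intervals of level $j-1$. Hence, with norms in $L^2(0,\tau)$,
\[
\|\vY_k\|\le C2^{-k}\sum_{i\ge1}2^{-i}\|\Delta_{k+i}\vA_k\| .
\]
Since $\vA_k=\int_0^{s_k}\vA_\vu'\dd s$, Bessel's inequality and \eqref{means} give, for each $i$,
\[
\sum_k\|\Delta_{k+i}\vA_k\|^2\le\int_0^1\sum_k\|\Delta_{k+i}\vA'_\vu(s)\|^2\dd s\le\frac L{2\pi}\|\nabla\vu\|^2_{L^2((0,\tau)\times B(z,R))}.
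\]
Put $n_k(t)=\|\nabla\vu(t)\|_{L^2(\cA_k^\Lambda)}$. Summing over the holes, and using \eqref{means} for the last bound, we find
\begin{equation}\label{three}
\frac1{L^2}\sum_{z,k}\Big(\frac{\|\vY_k\|^2}{r_k^2}+\|n_k\|^2\Big)\le\frac{C_\Lambda}L,\qquad\frac1{L^2}\sum_{z,k}\|\vA_k\|^2\le C .
\end{equation}

\emph{Step 2: one interval.} Let $\beta$ be a smooth nondecreasing function with $\beta=0$ on $[0,1/2]$ and $\beta=1$ on $[1,\infty)$. The function $b=\beta(Lr_kp/\delta)$ satisfies $|\partial_tb+\Div(b\vu)|\le C|\nabla\vu|$. Let $I$ be an interval of level $k$ which is not stalled, and let $\Psi_k$ belong to the direction of $\vV_I$. We test the equation for $b$ with $\Psi_k$ over $I$ and split
\[
\vu=\vV_I+\dot\vY_k+(\vu-\vA_k).
\]
By \eqref{Psi}, the terms at the ends of $I$ are at most $C\Lambda r_k^2$. The right-hand side of the equation and the part $\vu-\vA_k$ contribute at most $C_\Lambda r_k\int_In_k$.

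For the rough part $\dot\vY_k$ we integrate by parts in time and use the equation for $b$ once more, now tested with $\nabla\Psi_k$:
\[
\Big|\int_I\dot\vY_k\cdot\int b\nabla\Psi_k\Big|=\Big|\int_I\vY_k\cdot\frac{\mathrm d}{\mathrm dt}\int b\nabla\Psi_k\Big|\le C_\Lambda\int_I|\vY_k|\,(|\vA_k|+n_k).
\]
Divide by $|\vV_I|r_k>\delta r_k$ and apply the lower bound in \eqref{Psi}. We arrive at
\begin{equation}\label{oneI}
\frac1{r_k^2}\int_I\int_{\cA_k}b\le\frac C{\Lambda r_k^2}\int_I\int_{\cA_k^\Lambda}b+\frac{C\Lambda r_k}\delta+\frac{C_\Lambda}\delta\int_I\Big(n_k+\frac{|\vY_k|}{r_k}(|\vA_k|+n_k)\Big).
\end{equation}

\emph{Step 3: summation.} Multiply \eqref{oneI} by $L^{-2}$ and sum over $z$, $k$ and all intervals that are not stalled. Let $G_\ep$ be the part of $((0,\tau)\times\mathcal S)\setminus\cZ$ where $\Pi>\delta$. If $(t,x)\in G_\ep$ and $x\in\cA_k$, then $b=1$ at this point, and the interval of level $k$ containing $t$ is not stalled. So the left-hand side is at least $\fm(G_\ep)/4$.

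At a point of $\cA_k^\Lambda$ with $b>0$ we have $\min\{\Pi,\Lambda\}\ge\delta r/(2r_k)$. Therefore
\[
r_k^{-2}b\le4\delta^{-2}r^{-2}\,\Pi\min\{\Pi,\Lambda\}.
\]
By Lemma \ref{lem:press}, the first term on the right of \eqref{oneI} sums to at most $C\log\Lambda/(\delta^2\Lambda)+o(1)$. The second sums to at most $C/(\delta\Lambda)$, since $2^kr_k=\Lambda^{-2}$. The third sums to $o(1)$ by \eqref{three}. Thus $\limsup\fm(G_\ep)\le\delta^2$ for large $\Lambda$, and \eqref{equi} completes the proof.
\end{proof}

\subsection{The stalled region}

We fix $\Lambda$ as in Lemma \ref{lem:sweep}.

\begin{Lemma}\label{lem:stall}
We have $\cP\le\sqrt\kappa\,\cD+C\sqrt\delta+o(1)$.
\end{Lemma}

\begin{proof}
For each hole the maximal stalled intervals $I$ are disjoint. If $I$ has level $k$, write $r_I=r_k$ and $s_I=s_k$, so that $r_*=r_I$ on $I$. Define
\[
\tilde r(t)=\sup_{t'}\big(r_*(t')-L|t-t'|\big)_+,\qquad\phi=\min\{1,(2-r/\tilde r(t))_+\},\qquad\vw=\kappa L^{-1}\phi\,\Phi'(s)\,\vh_{\vU_z},
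\]
where $\phi=0$ if $\tilde r=0$. We sum $\vw$ over the holes. Then $\phi=1$ on $\cZ$, the field $\vw$ is Lipschitz and supported in $\mathcal S$, and $|\partial_t\vw|+|\nabla\vw|\le C/r$ for small $\ep$. Moreover,
\begin{equation}\label{gradw}
\nabla\vw=\kappa L^{-1}\phi\,\Phi'(s)\nabla\vh_{\vU_z}+O_\delta\Big(\frac{1_{\mathcal S}}{Lr}\big(1_{\{\tilde r<r<2\tilde r\}}+L^{-1}\big)\Big).
\end{equation}
The set $\{\tilde r<r<2\tilde r\}$ has $\fm$-measure $O(1/L)$. So the error in \eqref{gradw} tends to zero in $L^2$, and by \eqref{equi} its integral against $p$ tends to zero as well. Lemma \ref{lem:sweep} and \eqref{gamma} now give
\[
\cP\le-\int_0^\tau\!\!\int p\Div\vw+C\delta+o(1).
\]

Test \eqref{ns2} with $\vw$. The inertial terms and the forces are $o(1)$ by \eqref{inertia}. By \eqref{gradU}, \eqref{gradw} and the first identity in \eqref{ortho}, so is the integral of $\bS(\nabla\vU_\ep):\nabla\vw$. Consequently,
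\begin{equation}\label{PDQ}
\cP\le-\int_0^\tau\!\!\int\bS(\nabla\vv):\nabla\vw+C\delta+o(1)\le\cD^{1/2}Q^{1/2}+C\delta+o(1),\qquad Q=\int_0^\tau\!\!\int\bS(\nabla\vw):\nabla\vw .
\end{equation}

It remains to estimate $Q$. If $\tilde r(t)>0$, then $t$ lies within distance $r_I/L$ of a maximal stalled interval $I$ with $\tilde r(t)\le r_I$. This distance is $o(1)|I|$, and all lengths $|I|$ tend to zero uniformly. Let $\vU_I$ be the mean of $\vU_z$ over $I$. The second identity in \eqref{ortho}, \eqref{Phi} and $\#Z_\ep\le CL$ yield
\begin{equation}\label{Q}
Q\le\frac{\pi\kappa^2(3\mu+\lambda)}L\sum_z\sum_I|I|\,s_I|\vU_I|^2+C\delta+o(1).
\end{equation}

The mean of $\vv$ over $I\times\partial B(z,r_I)$ equals $\vV_I-\Phi(s_I)\vU_I+o(1)$. By \eqref{means} its modulus is at most $(s_Id_I)^{1/2}$, where
\[
d_I=\frac L{2\pi|I|}\int_I\|\nabla\vv\|^2_{L^2(B(z,R))}\dd t .
\]
Since $I$ is stalled, it follows that $s_I|\vU_I|\le(s_Id_I)^{1/2}+C\delta$ for small $\ep$. Multiplying by $|\vU_I|$ and using Young's inequality, we get $s_I|\vU_I|^2\le d_I+C\delta$.

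We insert this into \eqref{Q}. The intervals are disjoint and $\kappa(3\mu+\lambda)=2\mu$, so that
\[
Q\le\kappa\mu\int_0^\tau\!\!\int|\nabla\vv|^2+C\delta+o(1)\le\kappa\cD+C\delta+o(1).
\]
As $\cD$ is bounded, the claim follows from \eqref{PDQ}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:evol}}

Since $\kappa<1$, Lemmas \ref{lem:rel} and \ref{lem:stall} together with Young's inequality give
\[
\cE_\ep(\tau)\le C\int_0^\tau\cE_\ep\dd t+C\sqrt\delta+o(1)\qquad\text{for a.a. }\tau .
\]
The functions $\cE_\ep$ are uniformly bounded and do not depend on $\delta$. Let first $\ep\to0$, using Fatou's lemma, and then $\delta\to0$. We find that $\cE_*=\limsup_{\ep\to0}\cE_\ep$ satisfies $\cE_*(\tau)\le C\int_0^\tau\cE_*\dd t$ for a.a. $\tau$. By Gronwall's lemma, $\cE_*=0$ almost everywhere.\qed

\section{Three dimensions}\label{sec:3d}

We return to stationary flows, now with $N=3$. Let $\dot W^{1,2}$ be the completion of $C_c^\infty(\R^3;\R^3)$ in the norm $\|\nabla\cdot\|_{L^2}$. The symmetric form $\cQ(\vW,\vW')=\int_{\R^3}\bS(\nabla\vW):\nabla\vW'$ is coercive on this space, and we write $\cQ(\vW)=\cQ(\vW,\vW)$. For $\ve\in\R^3$ let $\mathcal K(\ve)=\{\vW\in\dot W^{1,2}:\vW=\ve\text{ on }K\}$. We introduce three capacities:
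\[
\cC_L(\ve)=\min_{\mathcal K(\ve)}\cQ,\qquad\cC_+(\ve)=\min_{\mathcal K(\ve),\ \Div\vW\le0}\cQ,\qquad\cC_S(\ve)=\min_{\mathcal K(\ve),\ \Div\vW=0}\cQ .
\]
They are convex and positively homogeneous of degree two. The first and the last are quadratic forms, given by symmetric matrices $\mathbb M_L$ and $\mathbb M_S$. The matrix $\mathbb M_S$ is the Stokes resistance of $K$, and the incompressible law of \cite{Al} reads $\vF=\sigma\mathbb M_S\vu$.

\begin{Theorem}\label{thm:3d}
Let $N=3$ and $\gamma>3$, and let $(\vr,\vu,\vF)$ be a limit as in Proposition \ref{prop:macro}. There is $c=c(K,\mu,\lambda)>0$ such that, a.e. in $\Omega$,
\[
|\vF|\le C|\vu|,\qquad\sigma\cC_L(\vu)\le\vF\cdot\vu\le\sigma\cC_+(\vu)\le(1-c)\,\sigma\cC_S(\vu).
\]
In particular, $(\vr,\vu)$ solves \eqref{limit} with the friction $\sigma\mathbb M_S\vu$ only if $\vu\equiv0$. This case is excluded if $\vf=0$ and $\vg$ is not a gradient.
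\end{Theorem}

\begin{proof}
Fix $\ve\in\R^3$ and $0\le\varphi\in C_c^\infty(\Omega)$. For a compactly supported $\vW\in\mathcal K(\ve)$ put $\vW_\ep=\sum_z\vW((x-z)/a)$. Then $\vW_\ep\rightharpoonup0$ in $W^{1,2}(\Omega)$, and $\int\varphi\,\bS(\nabla\vW_\ep):\nabla\vW_\ep\to\sigma\cQ(\vW)\int\varphi$. By \eqref{defect} and the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\limsup_{\ep\to0}\Big|\int\varphi\,\bS(\nabla\vu_\ep):\nabla\vW_\ep\Big|\le\Big(\int\varphi\,\vF\cdot\vu\Big)^{1/2}\Big(\sigma\cQ(\vW)\int\varphi\Big)^{1/2}.
\end{equation}
By Hardy's inequality, every element of $\mathcal K(\ve)$ is a limit in $\dot W^{1,2}$ of compactly supported ones.

\emph{Upper bound.} The field $\varphi(\ve-\vW_\ep)$ belongs to $W^{1,2}_0(\Omega_\ep)$, and $\bH_\ep$ converges strongly in $L^2$. Hence
\[
\langle\vF_\ep,\varphi\ve\rangle=\langle\vF_\ep,\varphi\vW_\ep\rangle=-\int\varphi\,\bS(\nabla\vu_\ep):\nabla\vW_\ep+\int\varphi\,p_\ep\Div\vW_\ep+o(1).
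\]
Since $p_\ep\ge0$ is bounded in $L^2$, the last integral is at most $C_\varphi\|(\Div\vW)_+\|_{L^2}$. We use \eqref{CS}, let $\vW$ tend to the minimizer for $\cC_+(\ve)$, and localize $\varphi$ at Lebesgue points. This gives
\[
\vF\cdot\ve\le(\vF\cdot\vu)^{1/2}(\sigma\cC_+(\ve))^{1/2}\quad\text{a.e. in }\Omega .
\]
By continuity in $\ve$, the inequality holds for all $\ve$ outside one null set. The choice $\ve=\vu(x)$ gives $\vF\cdot\vu\le\sigma\cC_+(\vu)$, and then $\ve=\vF(x)$ gives $|\vF|\le C|\vu|$.

\emph{Lower bound.} Let $\vW^L$ be the minimizer for $\cC_L(\ve)$. Its Euler--Lagrange equation shows that $\cQ(\vV,\vW^L)=\mathbb M_L\vm\cdot\ve$ for all $\vm\in\R^3$ and $\vV\in\mathcal K(\vm)$. Let $\vm_z$ be the mean of $\vu_\ep$ over $C_z$, and let $\zeta\in C_c^\infty(B_{1/2})$ equal $1$ near the origin. Then
\[
\vV_z(y)=\zeta(ay/\ep)\big(\vm_z-\vu_\ep(z+ay)\big)
\]
belongs to $\mathcal K(\vm_z)$. By Poincar\'e's inequality, $a\|\nabla\vV_z\|^2_{L^2}\le C\|\nabla\vu_\ep\|^2_{L^2(C_z)}$. For small $\ep$ we have $\int_{C_z}\bS(\nabla\vu_\ep):\nabla\vW_\ep=-a\cQ(\vV_z,\vW)$. Summation over $z$ gives
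\[
\limsup_{\ep\to0}\Big|\int\varphi\,\bS(\nabla\vu_\ep):\nabla\vW_\ep+\sigma\int\varphi\,\mathbb M_L\vu\cdot\ve\Big|\le C_\varphi\|\nabla(\vW-\vW^L)\|_{L^2}.
\]
Let $\vW\to\vW^L$ and localize \eqref{CS} as before. We obtain $\sigma\mathbb M_L\vu\cdot\ve\le(\vF\cdot\vu)^{1/2}(\sigma\cC_L(\ve))^{1/2}$, and the choice $\ve=\vu(x)$ proves the lower bound.

\emph{The gap.} By continuity and homogeneity it suffices to show that $\cC_+(\ve)<\cC_S(\ve)$ for $\ve\ne0$. Suppose that equality holds, and let $\vW$ be the minimizer for $\cC_S(\ve)$. The divergence maps $\mathcal K(0)$ onto $L^2(\R^3\setminus K)$, see \cite[Theorem III.3.6]{Ga}. So there is $q\in L^2(\R^3\setminus K)$ with
\[
\cQ(\vW,\vpsi)=\int q\Div\vpsi\qquad\text{for all }\vpsi\in\mathcal K(0).
\]
As $\vW$ is also a minimizer under the constraint $\Div\vW\le0$, we have $q\le0$. Moreover $\mu\Delta\vW=\nabla q$, so $q$ is harmonic and tends to zero at infinity. If $q\not\equiv0$, the maximum principle gives $-q\ge c/|x|$ for large $|x|$, which is not square integrable.

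Hence $q=0$, and $\vW=h\ve$ with the capacitary potential $h$ of $K$. Then $\ve\cdot\nabla h=\Div\vW=0$ in $\R^3$. This is impossible, because $h\in L^6(\R^3)$ and $h=1$ on $K$.

Finally, $\vF$ is determined by $(\vr,\vu)$ through \eqref{limit}, and $\vF\ne\sigma\mathbb M_S\vu$ wherever $\vu\ne0$. If $\vu\equiv0$, then $\vF=0$ and $\nabla p(\vr)=\vr\vf+\vg$. This proves the last two statements.
\end{proof}

\begin{Remark}
Stationary solutions are also finite energy weak solutions of \eqref{ns1}--\eqref{ns2}. Thus the incompressible law fails for the time dependent system in three dimensions as well. We do not know whether $\vF=\sigma\mathbb M_L\vu$. In three dimensions the drag is produced on the single scale $a$, where the velocity is not close to a constant, and our argument does not exclude dense gas in a recirculation zone.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{Al} G. Allaire, Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes, I and II, \emph{Arch. Rational Mech. Anal.} 113 (1990), 209--259 and 261--298.

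\bibitem{BO} P. Bella and F. Oschmann, Homogenization and low Mach number limit of compressible Navier--Stokes equations in critically perforated domains, \emph{J. Math. Fluid Mech.} 24 (2022), 79.

\bibitem{BFHZ} D. Breit, E. Feireisl, M. Hofmanov\'a and E. Zatorska, Compressible Navier--Stokes system with transport noise, \emph{SIAM J. Math. Anal.} 54 (2022), 4465--4494.

\bibitem{CO} N. Chaudhuri and F. Oschmann, Homogenization of compressible Navier--Stokes equations under a hard sphere pressure law, arXiv:2606.03716 (2026).

\bibitem{CM} D. Cioranescu and F. Murat, Un terme \'etrange venu d'ailleurs, in \emph{Nonlinear Partial Differential Equations and their Applications, Coll\`ege de France Seminar}, Vol. II, Pitman, 1982, 98--138.

\bibitem{DFL} L. Diening, E. Feireisl and Y. Lu, The inverse of the divergence operator on perforated domains with applications to homogenization problems for the compressible Navier--Stokes system, \emph{ESAIM Control Optim. Calc. Var.} 23 (2017), 851--868.

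\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989), 511--547.

\bibitem{FJN} E. Feireisl, B. J. Jin and A. Novotn\'y, Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier--Stokes system, \emph{J. Math. Fluid Mech.} 14 (2012), 717--730.

\bibitem{FL} E. Feireisl and Y. Lu, Homogenization of stationary Navier--Stokes equations in domains with tiny holes, \emph{J. Math. Fluid Mech.} 17 (2015), 381--392.

\bibitem{FNN} E. Feireisl, Y. Namlyeyeva and \v S. Ne\v casov\'a, Homogenization of the evolutionary Navier--Stokes system, \emph{Manuscripta Math.} 149 (2016), 251--274.

\bibitem{FNP} E. Feireisl, A. Novotn\'y and H. Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations, \emph{J. Math. Fluid Mech.} 3 (2001), 358--392.

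\bibitem{Ga} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{HKS} R. M. H\"ofer, K. Kowalczyk and S. Schwarzacher, Darcy's law as low Mach and homogenization limit of a compressible fluid in perforated domains, \emph{Math. Models Methods Appl. Sci.} 31 (2021), 1787--1819.

\bibitem{HNO} R. M. H\"ofer, \v S. Ne\v casov\'a and F. Oschmann, Quantitative homogenization of the compressible Navier--Stokes equations towards Darcy's law, preprint (2024).

\bibitem{Li} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models}, Oxford University Press, 1998.

\bibitem{LS} Y. Lu and S. Schwarzacher, Homogenization of the compressible Navier--Stokes equations in domains with very tiny holes, \emph{J. Differential Equations} 265 (2018), 1371--1406.

\bibitem{Ma} N. Masmoudi, Homogenization of the compressible Navier--Stokes equations in a porous medium, \emph{ESAIM Control Optim. Calc. Var.} 8 (2002), 885--906.

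\bibitem{NO} \v S. Ne\v casov\'a and F. Oschmann, Homogenization of the two-dimensional evolutionary compressible Navier--Stokes equations, \emph{Calc. Var. Partial Differential Equations} 62 (2023), 184.

\bibitem{NP} \v S. Ne\v casov\'a and J. Pan, Homogenization problems for the compressible Navier--Stokes system in 2D perforated domains, \emph{Math. Methods Appl. Sci.} 45 (2022), 7859--7873.

\bibitem{NS} A. Novotn\'y and I. Stra\v skraba, \emph{Introduction to the Mathematical Theory of Compressible Flow}, Oxford University Press, 2004.

\end{thebibliography}

\end{document}
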